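\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\title[The large box limit in the full range of amplitudes]{The large box limit of the nonlinear Schr\"odinger equation in the full range of amplitudes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear Schr\"odinger equation on a torus of side $L$, for localized data of size $\epsilon$, on the resonant time-scale. Buckmaster, Germain, Hani and Shatah showed that the continuous resonant (CR) equation describes the solution when $\epsilon$ is smaller than a negative power of $L$. We determine the limit $L\to\infty$ for all $0<\epsilon\le1$. The (CR) approximation holds whenever $\epsilon\to0$, with no relation between $\epsilon$ and $L$, and we find the exact order of its error in both parameters. For fixed $\epsilon$ it fails. In the mass-critical case it is restored by replacing the datum with its Euclidean scattering state. In the mass-supercritical case the limit is a different dynamics, in which a Euclidean scattering map acts at every rational time. The proof turns the equation into an ordinary differential equation on a space of wave packets, driven by a moving planar lattice.
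\end{abstract}

\maketitle

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation on a large torus}
Let $n,p\ge1$ be integers with $d:=np\ge2$. On $\T^n_L=\R^n/L\Z^n$ we consider
\begin{equation}\label{NLS}\tag{NLS}
-i\partial_tu+\frac1{2\pi}\Delta u=\kappa|u|^{2p}u,\qquad
u(0)=\frac1{L^n}\sum_{K\in\Z^n_L}g_0(K)e(K\cdot x),\qquad \kappa=\pm\epsilon^{2p}.
\end{equation}
The datum is the periodization of a fixed function on $\R^n$. Since $g_0$ may have any size, we take $0<\epsilon\le1$. The equation is mass-critical if $d=2$ and mass-supercritical if $d\ge3$.

The profile $a_K(t)=e(-t|K|^2)\widehat u_K(t)$ satisfies
\begin{equation}\label{profile}
-i\partial_ta_K=\frac{\kappa}{L^{2d}}\sum_{\mathcal S=0}e(t\Omega)\,a_{K_1}\overline{a_{K_2}}\cdots a_{K_{2p+1}},
\end{equation}
where $\mathcal S=\sum_j(-1)^{j-1}K_j-K$ and $\Omega=\sum_j(-1)^{j-1}|K_j|^2-|K|^2$. For the same equation on $\R^n$, the profile $h$ solves
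\begin{equation}\label{E}\tag{E}
-i\partial_th=\kappa\,\cE_t(h),\qquad
\cE_t(h)(K)=\int\delta_{\R^n}(\mathcal S)\,e(t\Omega)\,h(K_1)\overline{h(K_2)}\cdots h(K_{2p+1})\prod_jdK_j .
\end{equation}
The continuous resonant equation is
\begin{equation}\label{CR}\tag{CR}
-i\partial_tg=\pm\cT(g),\qquad \cT=2\int_\R\cE_t\,dt,
\end{equation}
with the sign of $\kappa$. Thus $\cT$ has kernel $\delta_{\R^n}(\mathcal S)\delta_\R(\Omega/2)$, as in \cite[Theorem 5]{BGHS}. The resonant time-scale is
\[
T_R=\frac{L^2}{|\kappa|\,c_L},\qquad
c_L=\begin{cases}\zeta(d-1)/\zeta(d)&\text{if }d\ge3,\\ (\log L)/\zeta(2)&\text{if }d=2.\end{cases}
\]

\subsection{Effective dynamics and the size of the data}
Faou, Germain and Hani \cite{FGH} derived \eqref{CR} for $n=2$, $p=1$ and $\epsilon<L^{-1-\gamma}$. Buckmaster, Germain, Hani and Shatah \cite{BGHS} treated higher dimensions and powers, and relaxed the condition to $\epsilon^2L^\gamma\ll1$ for any fixed $\gamma>0$. For $p=1$ they proved that $a_K(t)-g(t/T_R,K)$ is
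\[
O(\epsilon^2L^\gamma+L^{-1+\gamma})\quad\text{if }n\ge3,\qquad O(\epsilon^2L^\gamma+1/\log L)\quad\text{if }n=2,
\]
for $t\le MT_R$. In dimension two, a correction to \eqref{CR} lowers the error to $O(\epsilon^2L^\gamma+L^{-1/3+\gamma})$. Their proof combines normal forms of high order with Heath-Brown's circle method \cite{HB}.

Later work concerns the limit equation \cite{BGHS2}, the lattice point count \cite{DKMV}, systems under the same smallness condition \cite{Zh}, the case $n=p=1$ \cite{JM}, and the appearance of $\cT$ in Euclidean scattering expansions \cite{FM}. To our knowledge the range of $\epsilon$ in \cite{BGHS} has not been enlarged.

This range matters because of scaling. The function $\epsilon L^{1/p}u(L^2t,Lx)$ solves the equation with unit coupling on the unit torus, and its initial size in the scale-invariant space $\dot H^{n/2-1/p}$ is comparable to $\epsilon$. So the known results require the critical norm to decay like a power of the frequency. We ask what happens when it decays slowly, or not at all.

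\subsection{Revival times and rough statement of results}
Throughout, $r=a/q$ is a rational number in lowest terms, with $q\ge1$, and $t_r=rL^2/2$. At time $t_r$ the linear solution consists of $q^n$ copies of the initial bump, each multiplied by a factor of modulus $q^{-n/2}$. Near that time each copy should follow \eqref{E} with coupling $\kappa q^{-d}$. We prove that these revivals account for the whole nonlinear effect, to leading order.

If $\kappa q^{-d}$ is small, a revival changes the profile by about $\frac i2\kappa q^{-d}\cT(g)$. Summing over one period, and noting that $\sum_{q<L}\varphi(q)q^{-d}\approx c_L$, we recover \eqref{CR} and $T_R$. If $\kappa$ is not small, the full scattering maps must be kept.

To make this rigorous we extend \eqref{profile} to a continuous frequency variable. In a suitable Banach space the extended nonlinearity has size $(q\jb{t-t_r})^{-d}$ near $t_r$. The time integral of its \emph{norm} over a period is then no larger than its resonant part. A single integration by parts in time can therefore replace the normal forms, and no power of $L$ is lost.

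Several ingredients are borrowed. The space is a weighted Feichtinger algebra \cite{Fei,Gro}, and Lemma~\ref{l:rep} is a form of Janssen's representation of Gabor frame operators \cite{Jan}. The bound near $t_r$ is a multilinear relative of Bourgain's major arc estimate \cite{Bou}. We phrase it through a lattice moving on a closed horocycle, as is done for theta sums \cite{Mar}. Carles \cite{Car} described the successive foci of a harmonic oscillator by the scattering operator. Ionescu and Pausader \cite{IP} compared concentrated periodic solutions with Euclidean ones near a single focus.

\subsection{Main results}
Fix $\ell\ge0$ and $\sigma>0$ with $\sigma\neq d-2$, and put
\[
\delta(L)=\begin{cases}L^{-\min(\sigma,\,d-2)}&\text{if }d\ge3,\\ 1/\log L&\text{if }d=2.\end{cases}
\]
The spaces $X^\ell$, $Y^\sigma$ and $Z$ are defined at the end of this section. Each estimate on $a_K(t)$ below includes the assertion that the solution of \eqref{NLS} exists on the stated interval.

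\begin{theorem}\label{t1}
Let $g$ solve \eqref{CR} on $[0,M]$, with $g(0)=g_0$ and $\sup_t\|g(t)\|_{Y^\sigma}\le B$. There are $C,L_0,\epsilon_0>0$, depending on $B$ and $M$, such that for all $L\ge L_0$ and all $\epsilon\le\epsilon_0$,
\[
\sup_{0\le t\le MT_R}\big\|a_K(t)-g(t/T_R,K)\big\|_{X^\ell(\Z^n_L)}\le C\big(\epsilon^{2p}+\delta(L)\big).
\]
\end{theorem}

The space $X^{\ell+n+2,3n+3}$ of \cite[Theorem 1]{BGHS} embeds in $Y^\sigma$ for every $\sigma<2$, so Theorem~\ref{t1} contains that result. For Schwartz data and $d\ge3$ the rate in $L$ is $L^{2-d}$.

The second theorem improves \cite[Theorem 2]{BGHS}, whose space $X^{\ell+6,15}(\R^2)$ embeds in $Y^3$. The correction $\cC$ is the constant term in the expansion of the resonant sum, as it is there; see Proposition~\ref{p:C}.

\begin{theorem}\label{t2}
Let $n=2$ and $p=1$. Let $g\in C([0,M];Y^3)$ have norm at most $B$ and solve
\[
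-i\partial_tg=\pm\Big(\cT(g)+\frac{\zeta(2)}{\log L}\,\cC(g)\Big),\qquad g(0)=g_0 .
\]
Then the conclusion of Theorem~\ref{t1} holds with the bound $C(\epsilon^2+L^{-1})$.
\end{theorem}

Neither term in the error of Theorem~\ref{t1} can be reduced.

\begin{theorem}\label{t3}
Let $g$ be the local solution of \eqref{CR} with datum $g_0$, and let $\sigma>d-2$.
\begin{enumerate}
\item For every Schwartz function $g_0\ne0$ there are $t_*,c_*>0$ such that, for all $\epsilon\in(0,1]$ and all large $L$,
\[\sup_K|a_K(t_*)-g(t_*/T_R,K)|\ge c_*\epsilon^{2p}.\]
\item There are a Schwartz function $g_0$, numbers $M,c_*>0$ and a sequence $L\to\infty$ along which, for all sufficiently small $\epsilon$,
\[
\sup_{0\le t\le MT_R}\sup_K|a_K(t)-g(t/T_R,K)|\ge c_*\big(\epsilon^{2p}+\delta(L)\big).
\]
\end{enumerate}
\end{theorem}

Thus the error in the \eqref{CR} approximation tends to zero exactly when $\epsilon\to0$. We now remove this last restriction.

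Let $d\ge3$, and put $I_0=[0,\infty)$ and $I_r=\R$ for $r>0$. A solution of the \emph{revival system} on $[0,\tau_0]$ is a uniformly bounded family $h_r:I_r\to Y^\sigma$, indexed by the rationals $r\in[0,\tau_0]$, such that
\begin{equation}\label{RS}\tag{RS}
-i\partial_th_r=\kappa q^{-d}\cE_t(h_r),\qquad h_0(0)=g_0,\qquad
h_r(-\infty)=g_0+\sum_{0\le r'<r}\Delta_{r'}\quad(r>0).
\end{equation}
Here $\Delta_0=h_0(+\infty)-g_0$, and $\Delta_r=h_r(+\infty)-h_r(-\infty)$ for $r>0$. We set
\[
G(\tau)=g_0+\sum_{0\le r\le\tau}\Delta_r .
\]
So $G$ is obtained by composing scattering maps, one for each rational, in the order of the real line. We show in Section~\ref{s:large} that \eqref{RS} is locally well-posed. The \emph{revival arcs}
\[
J_r=\{t\in\R:\ q\jb{2(t-t_r)}<L\}
\]
are disjoint intervals, empty when $q\ge L$.

\begin{theorem}\label{t4}
Let $d\ge3$ and $0<\epsilon\le1$. Let $(h_r)$ solve \eqref{RS} on $[0,\tau_0]$, where $\epsilon^{2p}\tau_0\le M$, and let $\|h_r(t)\|_{Y^\sigma}\le B$. Put $F(t)=h_r(t-t_r)$ if $t\in J_r$, and $F(t)=G(2t/L^2)$ if $t$ lies in no arc. There are $C$ and $L_0$, depending on $B$ and $M$, such that for $L\ge L_0$,
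\[
\sup_{0\le t\le(\tau_0L^2-L)/2}\|a_K(t)-F(t,K)\|_{X^\ell(\Z^n_L)}\le C\delta(L).
\]
\end{theorem}

In particular, for fixed $\epsilon$ the profile at time $\tau L^2/2$ tends to $G(\tau)$ for every irrational $\tau<\tau_0$. If $g_0\ne0$, this limit jumps at every rational in $(0,\tau_0)$ with large enough denominator (Remark~\ref{r:jump}).

When $d=2$ and $\epsilon$ is fixed, $T_R$ is a small fraction of the period, and only the focus at $t=0$ is strong.

\begin{theorem}\label{t5}
Let $d=2$ and $0<\epsilon\le1$. Let $h$ solve \eqref{E} on $[0,\infty)$ with $h(0)=g_0$. Let $g$ solve \eqref{CR} on $[0,M]$ with $g(0)=h(+\infty)$. Suppose that both are bounded by $B$ in $Y^\sigma$. There are $C$ and $L_0$, depending on $B$ and $M$, such that for $L\ge L_0$ and $0\le t\le MT_R$,
\[
\big\|a_K(t)-g(t/T_R,K)-h(t,K)+h(+\infty,K)\big\|_{X^\ell(\Z^n_L)}\le C\,\frac{\log(2+\epsilon^{2p}\log L)}{\log L}.
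\]
\end{theorem}

As in \cite{BGHS}, these theorems assume that the limit problem has a solution. For defocusing equations that are not energy-supercritical, this is automatic.

\begin{theorem}\label{t6}
Let $\kappa>0$ and $(n-2)p\le2$, and let $g_0$ be a Schwartz function. For every $M$, the solutions required in Theorems~\ref{t1}, \ref{t4} and \ref{t5} exist, with a bound $B$ independent of $\epsilon\in(0,1]$.
\end{theorem}

Finally, convergence to \eqref{CR} needs no smoothness of $g_0$. Here a sequence $(a_K)$ is identified with the function equal to $a_K$ on $K+[0,1/L)^n$.

\begin{theorem}\label{t7}
Let $(n,p)\ne(1,2)$, and let $g\in C([0,M];Z)$ solve \eqref{CR}. Let $\epsilon\to0$ and $L\to\infty$ in any manner, and take any data on $\T^n_L$ with $\|a(0)-g(0)\|_Z\to0$. Then $\sup_{t\le MT_R}\|a(t)-g(t/T_R)\|_Z\to0$.
\end{theorem}

\begin{remark}
Theorem~\ref{t7} gives no rate, and it does not reach the scale-invariant Sobolev space. Its proof excludes the quintic equation on the circle, for which we lack the analogue of the Strichartz estimate of \cite{HK}. That equation is covered by Theorems~\ref{t1}, \ref{t3}, \ref{t5} and \ref{t6}.
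\end{remark}

\subsection*{Notations}
We write $e(x)=e^{2\pi ix}$, $\jb x=(1+|x|^2)^{1/2}$, $\Z_L=L^{-1}\Z$ and $(f_1,f_2)=\int f_1\overline{f_2}$. Fourier transforms are taken against $e(-x\cdot\xi)\,dx$. Euler's function is $\varphi$. We assume $L\ge3$. Constants may depend on $n$, $p$ and the regularity indices, but never on $L$ or $\epsilon$.

For $\lambda=(z,y)\in\R^{2n}$ let $U_\lambda f(\xi)=e(y\cdot\xi)f(\xi-z)$. Let $\phi(\xi)=2^{n/4}e^{-\pi|\xi|^2}$ and $\phi_\lambda=U_\lambda\phi$. For $s\ge0$ we set
\[
\|f\|_s=\|f\|_{Y^s}=\int_{\R^{2n}}|(f,\phi_\lambda)|\jb z^\ell\jb\lambda^s\,d\lambda,\qquad
\|f\|_Z=\sum_{j\in\Z^n}\|f\|_{L^2(j+[0,1)^n)} .
\]
Also $\|f\|_{X^\ell}=\sup\jb\xi^\ell|f(\xi)|$, and $X^{\ell,N}$ consists of the functions with $N$ derivatives in $X^\ell$. For a $(2p+1)$-linear operator $\mathcal A$, antilinear in its even entries, $\mathcal A(f)$ means $\mathcal A(f,\dots,f)$. Its norm from $(Y^s)^{2p+1}$ to $Y^{s'}$ is $\|\mathcal A\|_{s\to s'}$.

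\section{Lattice sums in phase space}

\subsection{Wave packets}
We use the standard facts \cite{Gro} that $Y^s$ is a Banach space in which Schwartz functions are dense, that $\bigcap_sY^s$ is the Schwartz space, and that
\begin{equation}\label{inv}
f=\int(f,\phi_\alpha)\phi_\alpha\,d\alpha .
\end{equation}
By \eqref{inv}, elements of $Y^0$ are continuous, and
\begin{equation}\label{sample}
\|f\|_{X^\ell}+\sup_\xi L^{-n}\sum_{K\in\xi+\Z^n_L}|f(K)|\lesssim\|f\|_0 .
\end{equation}
Integration by parts gives $|(f,\phi_\lambda)|\lesssim\jb z^{-\ell'}\jb y^{-N}\|f\|_{X^{\ell',N}}$. Hence $X^{\ell',N}\subset Y^s$ when $\ell'>\ell+s+n$ and $N>s+n$, which gives the embeddings quoted above.

Let $\nu$ be a measure on $\R^{2n}$ whose total variation on unit balls is bounded. Define
\[
V_\nu(f_1,f_2)=\int(f_1,U_\lambda f_2)\,U_\lambda\,d\nu(\lambda).
\]
We measure $\nu$ by testing it against the packets $\Psi_{A,A'}(\lambda)=e^{-\pi|\lambda-A|^2}e(A'\cdot\lambda)$:
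\[
[\nu]_\theta=\sup_{A,A'}\,(1+|A|+|A'|)^{-\theta}\,|\nu(\Psi_{A,A'})| .
\]

\begin{lemma}\label{l:tri}
For $s,\theta\ge0$,
\[
\|V_\nu(f_1,f_2)f_3\|_s\lesssim[\nu]_\theta\sum_{j=1}^3\|f_j\|_{s+\theta}\prod_{i\ne j}\|f_i\|_0 .
\]
\end{lemma}

\begin{proof}
Write $(z,y)^\circ=(y,-z)$. A Gaussian integration gives, for $\lambda=(z,y)$,
\begin{equation}\label{gauss}
(\phi_{\alpha_1},U_\lambda\phi_{\alpha_2})=c\;e\big(\tfrac12\lambda\cdot(\alpha_1+\alpha_2)^\circ-\tfrac12z\cdot y\big)\,e^{-\frac\pi2|\lambda-\alpha_1+\alpha_2|^2},
\end{equation}
where $|c|=1$ and $c$ does not depend on $\lambda$. Multiply by the conjugate of the same formula for the pair $(\alpha_4,\alpha_3)$. The quadratic phases cancel, and
\[
\big|(V_\nu(\phi_{\alpha_1},\phi_{\alpha_2})\phi_{\alpha_3},\phi_{\alpha_4})\big|=e^{-\frac\pi4|\beta|^2}|\nu(\Psi_{A,A'})|,
\]
with $\beta=\alpha_1-\alpha_2+\alpha_3-\alpha_4$, $2A=\alpha_1-\alpha_2-\alpha_3+\alpha_4$ and $2A'=(\alpha_1+\alpha_2-\alpha_3-\alpha_4)^\circ$. If $\alpha_j=(z_j,y_j)$, then
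\[
\jb{z_4}^\ell\jb{\alpha_4}^s(1+|A|+|A'|)^\theta\lesssim\jb\beta^{\ell+s+\theta}\max_{j\le3}\jb{\alpha_j}^{s+\theta}\prod_{j\le3}\jb{z_j}^\ell .
\]
Now expand $f_1,f_2,f_3$ by \eqref{inv}, and integrate first in $\alpha_4$.
\end{proof}

\subsection{Extension of the equation to continuous frequencies}
For $\xi\in\R^n$ define
\begin{equation}\label{N}
N_t(f_1,\dots,f_{2p+1})(\xi)=\frac1{L^{2d}}\sum_{\substack{K_j\in\xi+\Z^n_L\\ \mathcal S=0}}e(t\Omega)f_1(K_1)\overline{f_2(K_2)}\cdots f_{2p+1}(K_{2p+1}),
\end{equation}
where $K=\xi$ in $\mathcal S$ and $\Omega$. We shall solve
\begin{equation}\label{lift}
-i\partial_tf=\kappa N_t(f),\qquad f(0)=g_0,
\end{equation}
in $Y^0$. By \eqref{sample}, $a_K(t)=f(t,K)$ is then a summable solution of \eqref{profile}. It therefore gives the unique bounded solution of \eqref{NLS}. It also suffices to prove our upper bounds for $f$ in the norm $\|\cdot\|_0$.

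Consider the planar lattice of covolume one
\[
\Gamma_t=\{(k/L,\ Lk'-2tk/L):\ k,k'\in\Z\},
\]
which has period $L^2/2$ in $t$. Let $\Lambda_t$ be the set of $(z,y)\in\R^{2n}$ with $(z_i,y_i)\in\Gamma_t$ for each $i$. Let $\nu_t$ be $L^{-n}$ times counting measure on $\Lambda_t$. Let $\nu^\infty_t$ be the image of Lebesgue measure on $\R^n$ under $z\mapsto(z,-2tz)$.

\begin{lemma}\label{l:rep}
We have
\[N_t(f_1,\dots,f_{2p+1})=V_{\nu_t}(f_1,f_2)\cdots V_{\nu_t}(f_{2p-1},f_{2p})f_{2p+1}.\]
The same formula holds for $\cE_t$, with $\nu_t^\infty$ in place of $\nu_t$.
\end{lemma}

\begin{proof}
By density we may take the $f_j$ to be Schwartz. For $p=1$ put $K_1=\xi+z'$ and $K_3=\xi-z$, so that $\Omega=2z\cdot z'$. Let $\Phi=f_1\overline{f_2(\cdot-z)}$. Poisson summation gives
\[
L^{-n}\sum_{z'\in\Z^n_L}e(2tz\cdot z')\Phi(\xi+z')=\sum_{y\in L\Z^n-2tz}e(y\cdot\xi)\widehat\Phi(y),\qquad \widehat\Phi(y)=(f_1,U_{(z,y)}f_2).
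\]
Multiply by $L^{-n}f_3(\xi-z)$ and sum over $z$. For $\cE_t$ the sums are integrals, and only $y=-2tz$ appears.

For $p>1$ put $\xi'=K_3-K_4+\dots+K_{2p+1}$. Then $\Omega$ is the cubic phase of $(K_1,K_2,\xi';\xi)$ plus the phase of $(K_3,\dots,K_{2p+1};\xi')$. The claim follows by induction.
\end{proof}

\section{Sharp upper bounds on the nonlinearity}

\subsection{The revival arcs}
Let $\rho(t)$ be the minimum of $1$ and the length of a shortest nonzero vector of $\Gamma_t$. Note that $\rho\ge1/L$. Put
\[
m(t)=(L\rho(t))^{-d}.
\]
Up to sign, the primitive vectors of $\Gamma_t$ are $(0,L)$ and
\[
v_r=\frac qL\big(1,-2(t-t_r)\big),\qquad r=\frac aq\in\mathbb Q .
\]
Thus $J_r=\{t:|v_r|<1\}$. Two independent vectors of $\Gamma_t$ cannot both have length less than $1$, so the arcs are disjoint. We have $\rho=|v_r|$ on $J_r$, and $\rho=1$ off the arcs. Define $R_t$ by
\begin{equation}\label{dec}
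N_t=\sum_r\one_{J_r}(t)\,q^{-d}\cE_{t-t_r}+R_t .
\end{equation}

\begin{proposition}\label{p:bd}
For $s,\theta\ge0$,
\[
\|\cE_t\|_{s\to s}\lesssim\jb t^{-d},\qquad\|N_t\|_{s\to s}\lesssim m(t),\qquad\|R_t\|_{s+\theta\to s}\lesssim m(t)\rho(t)^\theta .
\]
Moreover $\|\cE_t(f)\|_s\lesssim\jb t^{-d}\|f\|_0^{2p}\|f\|_s$.
\end{proposition}

\begin{proof}
We begin in the plane. Let $\Gamma$ be a lattice of covolume one, and let $v\in\Gamma$ be primitive with $b=|v|\le2$. Let $\Psi=\Psi_{A,A'}$ be a planar packet, and put $H=1+|A|+|A'|$. We claim that
\begin{equation}\label{planar}
\Big|\sum_\Gamma\Psi\Big|+\Big|\int_\R\Psi(xv)\,dx\Big|\lesssim\frac1b,\qquad
\Big|\sum_\Gamma\Psi-\int_\R\Psi(xv)\,dx\Big|\lesssim\frac{(bH)^\theta}{b}.
\end{equation}
After a rotation, $v=(b,0)$ and $\Gamma=\{(jb+kb',k/b):j,k\in\Z\}$ for some $b'$. Poisson summation in $j$ writes $\sum_\Gamma\Psi$ as a sum over $(j,k)\in\Z^2$ of terms of modulus
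\[
b^{-1}e^{-\pi(j/b-A'_1)^2}e^{-\pi(k/b-A_2)^2}.
\]
The term $(0,0)$ equals $\int\Psi(xv)\,dx$. This proves the first bound, and also the second when $2bH\ge1$. If $2bH<1$, the remaining terms add up to $O(b^{-1}e^{-\pi/(4b^2)})$. This proves \eqref{planar}.

Packets on $\R^{2n}$, and the measures $\nu_t$ and $\nu_t^\infty$, are products over the $n$ planes $(z_i,y_i)$. Direct integration gives $[\nu_t^\infty]_0\lesssim\jb t^{-n}$. Now take for $v$ a shortest vector of $\Gamma_t$, which has length at most $2$ by Minkowski's theorem. We get $[\nu_t]_0\lesssim(L\rho)^{-n}$.

For $t\in J_r$ we have $L^{-1}\int\Psi(xv_r)\,dx=q^{-1}\int\Psi(z,-2(t-t_r)z)\,dz$. Replacing one planar factor at a time gives
\[
[q^{-n}\nu^\infty_{t-t_r}]_0\lesssim(L\rho)^{-n},\qquad[\nu_t-q^{-n}\nu^\infty_{t-t_r}]_\theta\lesssim(L\rho)^{-n}\rho^\theta .
\]
Apply Lemma~\ref{l:tri} to each of the $p$ factors in Lemma~\ref{l:rep}. To bound $R_t$ on $J_r$, telescope the product. In each term only one factor involves the difference of the two measures, so the index $\theta$ is lost only once. Off the arcs, $R_t=N_t$ and $\rho=1$.
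\end{proof}

Dominated convergence in the proof of Lemma~\ref{l:tri} shows that $N_t$ and $\cE_t$ are strongly continuous in $t$. Hence \eqref{lift}, \eqref{E} and \eqref{CR} are ordinary differential equations in every $Y^s$. By the last bound in Proposition~\ref{p:bd}, solutions of \eqref{E} and \eqref{CR} keep their regularity as long as they are bounded in $Y^0$.

\subsection{Integrals in time}

\begin{lemma}\label{l:int}
For every interval $I$ and $0<x\le1$,
\begin{equation}\label{dist}
|\{t\in I:\rho(t)<x\}|\lesssim x^2|I|+xL .
\end{equation}
Consequently
\[
\int_Im\,dt\lesssim1+\frac{c_L|I|}{L^2},\qquad\int_Im\rho^\sigma dt\lesssim\delta(L)\Big(1+\frac{c_L|I|}{L^2}\Big).
\]
\end{lemma}

\begin{proof}
If $\rho(t)<x$, then $|t-t_r|<xL/q$ for some $r$ with $q<xL$. The points $t_r$ with $Q\le q<2Q$ are at least $L^2/(8Q^2)$ apart. So for $Q\le L$, only $O(1+|I|Q^2/L^2)$ of them lie within $xL/Q$ of $I$. Multiplying by $xL/Q$ and summing over dyadic $Q\le xL$ gives \eqref{dist}. It follows that
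\[
\int_Im\rho^\theta dt\lesssim L^{-d}\sum_xx^{\theta-d}(x^2|I|+xL),
\]
where $x$ runs over the dyadic numbers in $[1/L,1]$. Take $\theta=0$ and $\theta=\sigma$.
\end{proof}

\section{Asymptotics of the resonant sum}

\subsection{The leading term}
We write $\tau=2t/L^2$ and $\omega(\tau)=\min\{1,\tau\log(2+1/\tau)\}$. The function $\omega$ is nondecreasing. In this subsection $\|\cdot\|$ stands for $\|\cdot\|_{s+\sigma\to s}$, with any fixed $s\ge0$.

\begin{proposition}\label{p:av}
For $t>0$,
\[
\Big\|\int_0^t\big(N_{t'}-\one_{J_0}(t')\cE_{t'}-c_LL^{-2}\cT\big)\,dt'\Big\|\lesssim\omega(\tau)+\delta(L)(1+c_L\tau).
\]
\end{proposition}

\begin{proof}
Insert \eqref{dec}. By Proposition~\ref{p:bd} and Lemma~\ref{l:int}, the remainder $R$ contributes $O(\delta(L)(1+c_L\tau))$.

At most one arc $J_r$ with $r>0$ contains $t$. For this arc $t>(L^2-L)/(2q)$, so $q>1/(2\tau)$. Including or omitting it therefore costs $O(q^{-d})=O(\omega(\tau))$. Any other nonempty arc with $r>0$ lies in $[0,t]$ if $r\le\tau$, and misses $[0,t]$ otherwise. For a nonempty arc,
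\[
\int_{J_r}\cE_{t'-t_r}\,dt'=\tfrac12\cT+O\big((q/L)^{d-1}\big).
\]
Let $n_q$ be the number of integers in $[1,\tau q]$ that are prime to $q$. Since $n_q\le\tau q$, these errors add up to $O(\tau L^{2-d})$, which is admissible. The main term is $\frac12\cT\sum_{q<L}n_qq^{-d}$.

Let $\mathrm d(q)$ be the number of divisors of $q$. M\"obius inversion and the trivial bound give $|n_q-\tau\varphi(q)|\le\min(\mathrm d(q),\tau q)$. Splitting at $q=1/\tau$, we find
\[
\sum_qq^{-2}\min(\mathrm d(q),\tau q)\lesssim\omega(\tau).
\]
Finally, $\sum_{q<L}\varphi(q)q^{-d}=c_L+O(L^{2-d})$. So the main term equals $c_LtL^{-2}\cT$ up to admissible errors.
\end{proof}

Let $\overline N$ be the mean of $N_t$ over its period $L^2/2$. It is the resonant sum, that is, \eqref{N} restricted to $\Omega=0$.

\begin{corollary}\label{c:av}
For $t\ge0$,
\begin{align}
\Big\|\int_0^t(N_{t'}-c_LL^{-2}\cT)\,dt'\Big\|&\lesssim1+\delta(L)c_L\tau,\label{ava}\\
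\|L^2\overline N-c_L\cT\|&\lesssim\delta(L)c_L,\label{avb}\\
\Big\|\int_0^t(N_{t'}-\overline N)\,dt'\Big\|&\lesssim1.\label{avc}
\end{align}
\end{corollary}

\begin{proof}
The first bound holds because $\int\|\cE_t\|\,dt\lesssim1$. Dividing it by $\tau$ and letting $t\to\infty$ gives the second. In the third we may assume $\tau\le1$, by periodicity. It then follows from the first two, since $\delta(L)c_L\lesssim1$.
\end{proof}

\subsection{The correction in dimension two}
For a fixed smooth weight, expansions of the following kind are known \cite{HB,Getz}. We need one that is uniform over wave packets.

\begin{proposition}\label{p:C}
Let $n=2$ and $p=1$. There is a trilinear operator $\cC$, independent of $L$, with $\|\cC\|_{3\to1}\lesssim1$ and
\[
\|L^2\overline N-c_L\cT-\cC\|_{3\to0}\lesssim L^{-1}\log L .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a scalar sum.}
The operators $\overline N$ and $\cT$ correspond, as in Lemma~\ref{l:rep}, to the mean $\overline\nu$ of $\nu_t$ and to $\nu^{\cT}=2\int\nu_t^\infty dt$. Given a packet $\Psi$, put $W(z,z')=\int\Psi(z,y)e(y\cdot z')\,dy$. Up to a unimodular factor, $W$ is a packet $\Psi_{A,A'}$, and $H=1+|A|+|A'|$ is comparable to the same quantity for $\Psi$.

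For $x\in\R^2\setminus\{0\}$ and $\theta\in S^1$ put
\[
\Theta(x)=\sum_{(j,k)\in\Z^2\setminus\{0\}}W(jx,kx^\perp),\qquad w(\theta)=\int_{\R^2}W(b\theta,b'\theta^\perp)\,db\,db'.
\]
Polar coordinates give $\nu^\cT(\Psi)=\frac12\int_{S^1}w$. Poisson summation gives
\begin{equation}\label{prim}
L^2\overline\nu(\Psi)=L^{-2}\sum_{\substack{z,z'\in\Z_L^2\\ z\cdot z'=0}}W(z,z')=L^{-2}W(0)+\frac1{2L^2}\sum_{v\text{ prim.}}\Theta(v/L),
\end{equation}
where $v$ runs over the primitive vectors of $\Z^2$.

We show that $L^2\overline\nu(\Psi)-c_L\nu^\cT(\Psi)$ converges, with error $O(H^3L^{-1}\log L)$. By Lemma~\ref{l:tri}, the operators $L^2\overline N-c_L\cT$ are then Cauchy, and converge at the stated rate. The bound on $\|\cC\|_{3\to1}$ follows from \eqref{avb} and Fatou's lemma.

\emph{Step 2: removing the singularity of $\Theta$.}
Let $\chi$ be smooth and radial, equal to $1$ for $|x|\le\frac12$ and to $0$ for $|x|\ge1$. Put
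\[
\Theta_1=\Theta-|x|^{-2}w(x/|x|)\chi,\qquad\Theta_2=-|x|^{-2}w(x/|x|)\,x\cdot\nabla\chi .
\]
We claim that for $i=1,2$,
\begin{equation}\label{maj}
|\Theta_i|\lesssim P,\qquad|\nabla\Theta_i|\lesssim\frac{H^2P}{|x|+H^{-1}},\qquad P(x)=\big(1+(|x|+H^{-1})^{-2}\big)e^{-|x|^2/(8H^2)} .
\end{equation}
We have $|\lambda||\nabla W(\lambda)|\lesssim H^2e^{-|\lambda-A|^2}$. The points $(jx,kx^\perp)$ form a square grid of mesh $|x|$ in a plane. Hence $|\Theta|+H^{-2}|x||\nabla\Theta|$ is $O(1+|x|^{-2})$ everywhere, and $O(e^{-|x|^2/8})$ for $|x|\ge2H$. Similarly $|w|+H^{-2}|w'|\lesssim1$. This proves \eqref{maj} for $\Theta_2$, and for $\Theta_1$ when $|x|\ge1/(4H)$.

For $|x|<1/(4H)$, Poisson summation gives
\[
\Theta_1(x)=-W(0)+|x|^{-2}\sum_{k\in\Z^2\setminus\{0\}}\widetilde W_{x/|x|}(k/|x|),
\]
where $\widetilde W_\theta(\eta)$ is the Fourier transform of $(b,b')\mapsto W(b\theta,b'\theta^\perp)$. This is a Gaussian centred within distance $H$ of the origin. It and its first derivatives in $(\theta,\eta)$ are $O(e^{-|\eta|^2})$ for $|\eta|\ge4H$. So $\Theta_1$ and $\nabla\Theta_1$ are $O(1)$ in this region, and \eqref{maj} is proved.

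\emph{Step 3: summation.}
The majorants in \eqref{maj} are radial and decreasing, with $\int P\lesssim H^2$ and $\int P/|x|\lesssim H$. For $b\le1$, comparing each term with the integral over its cell of side $b$ gives
\[
\sum_{v\in\Z^2\setminus\{0\}}\Theta_i(bv)=b^{-2}\int\Theta_i+O(H^3/b).
\]
For $b>1$, both the sum and the main term are $O(H^2/b^2)$. M\"obius inversion, with $b=j/L$ and $j\ge1$, yields
\begin{equation}\label{mob}
L^{-2}\sum_{v\text{ prim.}}\Theta_i(v/L)=\frac1{\zeta(2)}\int\Theta_i+O(H^3L^{-1}\log L).
\end{equation}
This treats the contribution of $\Theta_1$ to \eqref{prim}. The singular part contributes $\frac12\Xi(L)$, where
\[
\Xi(L)=\sum_{v\text{ prim.}}|v|^{-2}w(v/|v|)\chi(v/L).
\]
Now $L\,\Xi'(L)$ is the left side of \eqref{mob} for $i=2$, and $\int\Theta_2=\int_{S^1}w$. Integrating in $L$ gives
\[
\Xi(L)=c_L\int_{S^1}w+\text{const}+O(H^3L^{-1}\log L).\qedhere
\]
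\end{proof}

\subsection{A lower bound}
Put $\cD_L=L^{d-2}(L^2\overline N-c_L\cT)$. By \eqref{avb}, $\|\cD_L\|_{s+\sigma\to s}\lesssim1$ whenever $\sigma>d-2$.

\begin{proposition}\label{p:low}
There is a Schwartz function $g_0$ with $\limsup_{L\to\infty}\|\cD_L(g_0)\|_{L^2}>0$.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{N} and \eqref{E}, $\cD_L$ is symmetric in its odd entries and in its even entries. Polarization then gives $\cD_L(f_1,\dots,f_{2p+1})\to0$ in $L^2$ for all Schwartz functions $f_j$.

Identify $(\R^{2n})^p$ with $(\R^2)^d$, so that $\Lambda_t^p=\Gamma_t^d$. Let $\mathfrak m_L$ be the mean over a period of counting measure on $\Gamma^d_t$, minus $2c_LL^{d-2}\int(\nu_t^\infty)^{\otimes p}dt$. By Lemma~\ref{l:rep},
\begin{equation}\label{test}
\big(\cD_L(\phi_{\alpha_1},\dots,\phi_{\alpha_{2p}},\phi),\phi\big)=\int(U_{\lambda_1}\cdots U_{\lambda_p}\phi,\phi)\prod_{j=1}^p(\phi_{\alpha_{2j-1}},U_{\lambda_j}\phi_{\alpha_{2j}})\,d\mathfrak m_L .
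\end{equation}
The first factor in the integrand is smooth and has no zeros. By \eqref{gauss}, the product is a fixed quadratic phase times a Gaussian packet, whose centre and frequency range over all values as $\alpha$ varies. So, by the inversion formula on $\R^{2d}$, every $\Phi\in C_c^\infty(\R^{2d})$ is a superposition of these integrands, with coefficients decaying rapidly in $\alpha$.

The left side of \eqref{test} tends to zero, and is bounded by a polynomial in $\alpha$ uniformly in $L$. Hence $\mathfrak m_L(\Phi)\to0$ for all such $\Phi$.

On the other hand, by \eqref{dist} there is $x_0>0$ such that $\rho\ge x_0$ during at least half of the period. At those times $\Gamma_t$ has a basis of vectors of length at most some constant $C_0$. Choose $\Phi(\gamma_1,\dots,\gamma_d)\ge0$ supported in $\{\det(\gamma_1,\gamma_2)\ne0\}$, with $\Phi\ge1$ where $|\det(\gamma_1,\gamma_2)|=1$ and $\max|\gamma_j|\le C_0$. The measures $(\nu_t^\infty)^{\otimes p}$ are carried by tuples of parallel vectors, so they annihilate $\Phi$. Therefore $\mathfrak m_L(\Phi)\ge\frac12$, a contradiction.
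\end{proof}

\section{Averaging and proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}

In this section and the next, constants may depend on $B$ and $M$.

\subsection{Stability}
For a function $F(t)$ with values in $Y^0$, define the residual
\[
\operatorname{Res}F(t)=F(t)-g_0-i\kappa\int_0^tN_{t'}(F(t'))\,dt'.
\]

\begin{lemma}\label{l:stab}
Let $T\le MT_R$, and let $F:[0,T]\to Y^0$ be piecewise continuous with $\|F\|_0\le B$. If $\eta=\sup_t\|\operatorname{Res}F(t)\|_0$ is small enough in terms of $B$ and $M$, then the solution $f$ of \eqref{lift} exists on $[0,T]$, and $\|f-F\|_0\lesssim\eta$ there.
\end{lemma}

\begin{proof}
As long as $\|f\|_0\le B+1$, Proposition~\ref{p:bd} gives
\[
\|(f-F)(t)\|_0\le\eta+C|\kappa|\int_0^tm(t')\|(f-F)(t')\|_0\,dt'.
\]
By Lemma~\ref{l:int},
\begin{equation}\label{tot}
|\kappa|\int_0^Tm\,dt\lesssim|\kappa|+T/T_R\le1+M .
\end{equation}
Gronwall's inequality and a continuity argument complete the proof.
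\end{proof}

Let $\gamma$ be bounded in $Y^s$, with $\int_0^T\|\gamma'\|_s\,dt\lesssim1$. For a family $\mathcal A_t$ of multilinear operators, integration by parts gives
\begin{equation}\label{ibp}
\sup_{t\le T}\Big\|\int_0^t\mathcal A_{t'}(\gamma(t'))\,dt'\Big\|_0\lesssim\sup_{t\le T}\Big\|\int_0^t\mathcal A_{t'}\,dt'\Big\|_{s\to0}.
\end{equation}
We apply this with $\gamma(t)=g(t/T_R)$ and $T=MT_R$. On this interval $|\kappa|c_L\tau\le2M$.

\begin{proof}[Proof of Theorem~\ref{t1}]
We have $-i\gamma'=\kappa c_LL^{-2}\cT(\gamma)$, so $\int_0^T\|\gamma'\|_\sigma\,dt\lesssim1$, and
\[
\operatorname{Res}\gamma(t)=-i\kappa\int_0^t(N_{t'}-c_LL^{-2}\cT)(\gamma)\,dt' .
\]
By \eqref{ibp} and \eqref{ava},
\begin{equation}\label{res1}
\|\operatorname{Res}\gamma\|_0\lesssim|\kappa|+M\delta(L).
\end{equation}
Lemma~\ref{l:stab} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
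Now $-i\gamma'=\kappa L^{-2}(c_L\cT+\cC)(\gamma)$, so $\int_0^T\|\gamma'\|_1dt\lesssim1$, and
\[
\operatorname{Res}\gamma(t)=-i\kappa\int_0^t(N_{t'}-\overline N)(\gamma)\,dt'-i\kappa L^{-2}\int_0^t(L^2\overline N-c_L\cT-\cC)(\gamma)\,dt'.
\]
The first term is $O(|\kappa|)$, by \eqref{ibp} and \eqref{avc} with $\sigma=1$. By Proposition~\ref{p:C}, the second is $O(c_L^{-1}L^{-1}\log L)=O(L^{-1})$. Apply Lemma~\ref{l:stab}.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem~\ref{t3}]
(1) Since $m\le1$, the solution of \eqref{lift} satisfies $f(t)=g_0+O(|\kappa|t)$ in $Y^0$ on a time interval independent of $L$ and $\epsilon$. For $t\le1$ we have $\rho\lesssim1/L$, so $N_t(g_0)=\cE_t(g_0)+O(1/L)$. Also $\gamma(t)=g_0+O(|\kappa|tc_L/L^2)$. Therefore
\[
(f-\gamma)(t_*)=i\kappa t_*\big(\cE_0(g_0)+o(1)\big)
\]
in $Y^0$ as $t_*\to0$ and $L\to\infty$, uniformly in $\epsilon$. The function $\cE_0(g_0)$ is the Fourier transform of $|\check g_0|^{2p}\check g_0$, so it is continuous and nonzero. Fix $t_*$ small, and evaluate at a lattice point near a maximum of $|\cE_0(g_0)|$.

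(2) Take $g_0$ from Proposition~\ref{p:low}. The functions $\cD_L(g_0)$ form a bounded set in the Schwartz space. Hence $\sup_{K\in\Z^n_L}|\cD_L(g_0)(K)|\ge c_0>0$ along a sequence $L\to\infty$.

Let $M$ be small; the constants below do not depend on it. By \eqref{res1}, $\|f-\gamma\|_0\lesssim|\kappa|+M\delta(L)$ on $[0,T]$. Write
\[
(f-\gamma)(T)=i\kappa\int_0^T\big[N_t(f)-N_t(\gamma)\big]dt+i\kappa\int_0^T(N_t-\overline N)(\gamma)\,dt+i\kappa L^{-d}\int_0^T\cD_L(\gamma)\,dt .
\]
By \eqref{tot}, the first term is $O(|\kappa|+M^2\delta(L))$. By \eqref{avc}, the second is $O(|\kappa|)$. The third equals
\[
\pm ic_L^{-1}L^{2-d}\big(M\cD_L(g_0)+O(M^2)\big),
\]
and $c_L^{-1}L^{2-d}$ is comparable to $\delta(L)$. Fixing $M$ small, we get $\sup_K|(f-\gamma)(T,K)|\ge c_1\delta(L)-C|\kappa|$ along the sequence, with $c_1>0$. Combine this with part (1).
\end{proof}

\section{Data of size one and proof of Theorems \ref{t4} and \ref{t5}}\label{s:large}

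\subsection{The revival system}
Let $d\ge3$, so that $\sum_{0\le r\le\tau_0}q^{-d}\lesssim1+\tau_0$. For $t\in I_r$ define
\[
\vartheta(r,t)=\sum_{0\le r'<r}q'^{\,-d}\int_{I_{r'}}\jb{t'}^{-d}dt'+q^{-d}\int_{I_r\cap(-\infty,t)}\jb{t'}^{-d}dt' .
\]
The intervals $\vartheta(r,I_r)$, $r\le\tau_0$, are disjoint. They lie in $[0,\vartheta_0]$, where $\vartheta_0\lesssim1+\tau_0$ is the sum of their lengths. So they fill this interval up to a null set.

Setting $\mathbf h(\vartheta(r,t))=h_r(t)$ turns \eqref{RS} into
\[
\mathbf h(\vartheta)=g_0+i\kappa\int_0^\vartheta\mathcal P_{\vartheta'}(\mathbf h(\vartheta'))\,d\vartheta',\qquad\mathcal P_{\vartheta(r,t)}=\jb t^d\cE_t .
\]
The operators $\mathcal P_\vartheta$ are strongly measurable and uniformly bounded on each $Y^s$. Picard iteration gives a unique maximal solution. It covers $[0,\tau_0]$ if $|\kappa|(1+\tau_0)\|g_0\|_0^{2p}$ is small. In general it continues, and keeps its regularity, as long as it is bounded in $Y^0$. The values of $G$ are values of the continuous function $\mathbf h$.

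\begin{proof}[Proof of Theorem~\ref{t4}]
Every arc that meets $[0,(\tau_0L^2-L)/2]$ has $0\le r\le\tau_0$. So $F$ is well defined, piecewise continuous and bounded by $B$ in $Y^\sigma$. By \eqref{dec},
\[
\operatorname{Res}F(t)=\Big[F(t)-g_0-i\kappa\sum_rq^{-d}\int_{[0,t]\cap J_r}\cE_{t'-t_r}\big(h_r(t'-t_r)\big)dt'\Big]-i\kappa\int_0^tR_{t'}(F)\,dt'.
\]
The last term is $O(\delta(L))$, by Proposition~\ref{p:bd} and Lemma~\ref{l:int}.

The arcs are ordered like their centres. By \eqref{RS}, the bracket is therefore a sum of integrals of $i\kappa q^{-d}\cE_{t'}(h_r(t'))$ over subsets of $I_r\setminus(J_r-t_r)$, at most one for each $r\le\tau_0$. At most $\tau_0q$ positive rationals $r\le\tau_0$ have denominator $q$. So the bracket is bounded by a constant times
\[
|\kappa|\Big(L^{1-d}+\tau_0\sum_{q\ge1}q^{1-d}\min(1,q/L)^{d-1}\Big)\lesssim L^{2-d}\le\delta(L).
\]
Lemma~\ref{l:stab} completes the proof.
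\end{proof}

\begin{remark}\label{r:jump}
Fix $\epsilon$ and an irrational $\tau<\tau_0$. Then $\|F(\tau L^2/2)-G(\tau)\|_0\lesssim\sum_{|r-\tau|<1/L}q^{-d}\to0$. This gives the convergence stated after Theorem~\ref{t4}.

As for the jumps, the range of $\mathbf h$ is compact in $Y^0$, and $\|\mathbf h\|_{L^2}$ is constant. The quantity $(\cT(f),f)$ is twice the integral of $|v|^{2p+2}$ over $\R^{1+n}$, where $v$ is the free solution with profile $f$. If $g_0\ne0$, it is therefore bounded below on the range of $\mathbf h$. Since
\[
\Delta_r=\tfrac i2\kappa q^{-d}\cT(h_r(-\infty))+O(\kappa^2q^{-2d})\qquad(r>0),
\]
we get $\|\Delta_r\|_{L^2}\gtrsim|\kappa|q^{-d}$ for all large $q$.
\end{remark}

\subsection{The mass-critical case}

\begin{proof}[Proof of Theorem~\ref{t5}]
Let $\gamma(t)=g(t/T_R)$ and $F=\gamma+h-h(+\infty)$. Then $F(0)=g_0$ and
\[
\|F-\gamma\|_\sigma\lesssim\jb t^{-1},\qquad\|F-h\|_\sigma=\|\gamma(t)-\gamma(0)\|_\sigma\lesssim c_LL^{-2}t .
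\]
With $N'_t=N_t-\one_{J_0}(t)\cE_t$, we have $\operatorname{Res}F=-i\kappa(I+II+III)$, where
\begin{align*}
I&=\int_0^t(N'_{t'}-c_LL^{-2}\cT)(\gamma)\,dt',\\
II&=\int_0^t\big[N'_{t'}(F)-N'_{t'}(\gamma)\big]dt',\\
III&=\int_0^t\big[\one_{J_0}\cE_{t'}(F)-\cE_{t'}(h)\big]dt'.
\end{align*}
By \eqref{ibp} and Proposition~\ref{p:av},
\[
|\kappa|\|I\|_0\lesssim|\kappa|\,\omega\Big(\frac{2M}{|\kappa|c_L}\Big)+\frac1{\log L}\lesssim\frac{\log(2+|\kappa|\log L)}{\log L}.
\]
On $J_0$ we have $N'=R$. Off $J_0$ we have $N'=N$ and $\|F-\gamma\|_0\lesssim1/L$. Hence Lemma~\ref{l:int} gives
\[
|\kappa|\|II\|_0\lesssim|\kappa|\int_0^{MT_R}m\,(\rho^\sigma+L^{-1})\,dt\lesssim\frac1{\log L}.
\]
Finally,
\[
\|III\|_0\lesssim c_LL^{-2}\int_0^Lt\jb t^{-2}dt+\frac1L\lesssim\frac1L .
\]
Apply Lemma~\ref{l:stab}.
\end{proof}

\section{Global solutions and rough data}

\subsection{Proof of Theorem \ref{t6}}
Put $b=2+4/n$, $b_*=p(n+2)$ and $\|f\|_{\Sigma^k}=\|\jb\xi^kf\|_{L^2}+\|\nabla^kf\|_{L^2}$. By the Cauchy--Schwarz inequality, $\Sigma^k\subset Y^0$ for $k>n+\ell$. All our solutions remain in the Schwartz space while they exist, so it suffices to bound them in $\Sigma^k$ for one such $k$.

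Let $v$ be the function on $\R^{1+n}$ with profile $h$, that is, $\widehat v(t)=e(t|\xi|^2)h(t)$. Multiplying $h$ by $\xi$ corresponds to applying $D=\nabla$ to $v$. Differentiating $h$ corresponds to applying $D=te^{i\psi}\nabla e^{-i\psi}$, for a real quadratic function $\psi=\psi_t(x)$. Both statements hold up to constants. In both cases the H\"older and Gagliardo--Nirenberg inequalities give
\[
\|D^k(|v|^{2p}v)\|_{L^{b'}_{t,x}}\lesssim\|v\|^{2p}_{L^{b_*}_{t,x}}\|D^kv\|_{L^b_{t,x}} .
\]
With the Euclidean Strichartz estimates, this has two consequences.

First, if $v$ is the free solution with profile $g$, then
\begin{equation}\label{tameT}
\|\cT(g)\|_{\Sigma^k}\lesssim\|v\|^{2p}_{L^{b_*}}\|g\|_{\Sigma^k},\qquad\|v\|_{L^{b_*}}\lesssim\min\big(\|\jb\xi^{\frac n2-\frac1p}g\|_{L^2},\|g\|_Z\big).
\end{equation}
Second, let $h$ solve \eqref{E} with coupling $\kappa'\in(0,1]$, on an interval where $\|v\|_{L^{b_*}}\le E$. Split the interval into pieces on which this norm is small. We obtain
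\begin{equation}\label{tameE}
\|h(t)-h(t')\|_{\Sigma^k}\le C(E)\,\kappa'\|h(t')\|_{\Sigma^k}.
\end{equation}

The flow of \eqref{CR} conserves $\|g\|_{L^2}$, because $(\cT(g),g)$ is real. It conserves $\||\xi|g\|_{L^2}$, because $\operatorname{Im}(\cE_t(g),|\xi|^2g)$ is a constant multiple of $\frac d{dt}\|v(t)\|_{L^{2p+2}}^{2p+2}$, with $v$ the free solution. Since $\frac n2-\frac1p\le1$, \eqref{tameT} and Gronwall's inequality show that $g$ is global. This argument works for either sign.

For \eqref{E} we use the following scattering theorem. If $np\ge2$ and $(n-2)p\le2$, every $H^1$ solution of the defocusing equation on $\R^n$ with unit coupling is global and satisfies
\[
\|v\|_{L^{b_*}(\R^{1+n})}\le C(\|v(0)\|_{H^1})\,\|v(0)\|_{H^1},
\]
with $C$ nondecreasing. See \cite{Dod} for $np=2$, \cite{GV,Nak,CKSTT1} for the intermediate cases, and \cite{CKSTT2,RV} for $(n-2)p=2$. The linear behaviour near zero comes from the small data theory.

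Applied to $\kappa'^{1/(2p)}v$, this theorem bounds $\|v\|_{L^{b_*}}$ in terms of mass and energy, uniformly for couplings $\kappa'\in(0,1]$. Then \eqref{tameE} bounds $h$ on $[0,\infty)$. This gives the solutions required in Theorems~\ref{t1} and \ref{t5}.

Now consider the maximal solution of \eqref{RS}. Its mass is constant. The potential energy of $h_r$ vanishes as $|t|\to\infty$. So the absolutely continuous function $\||\xi|\mathbf h\|_{L^2}^2$ has zero increment across each complete interval $\vartheta(r,I_r)$ with $r>0$. These intervals have full measure beyond the first one. Hence every $h_r$ has the same energy as $h_0$, and \eqref{tameE} applies to all of them with one value of $E$.

Let $y(\tau)=\|g_0\|_{\Sigma^k}+\sum_{r\le\tau}\|\Delta_r\|_{\Sigma^k}$. This is a pure jump function, and by \eqref{tameE} the jump of $\log y$ at $r$ is at most $C\kappa q^{-d}$. Therefore $y(\tau)\le\|g_0\|_{\Sigma^k}e^{C\kappa(1+\tau)}$. One more application of \eqref{tameE} bounds $h_r(t)$ itself. So the solution is global, and it is bounded uniformly in $\epsilon$ for $\kappa\tau_0\le M$. \qed

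\subsection{Proof of Theorem \ref{t7}}
Let $P_j$ be the projection onto frequencies in $j+[0,1)^n$, and put $\beta=2p+2$. The norm $\|a(t)\|_Z$ is comparable to $\|u(t)\|_*=\sum_j\|P_ju(t)\|_{L^2(\T^n_L)}$.

We use two Strichartz estimates on the unit torus, for data with frequencies in a cube of side $N\ge2$.
\begin{itemize}
\item If $\beta>2+4/n$, the free evolution maps $L^2$ to $L^\beta([0,1]\times\T^n)$ with norm $O(N^{\frac n2-\frac{n+2}\beta})$ \cite{BD,KV}.
\item If $n=2$, it maps $L^2$ to $L^4([0,1/\log N]\times\T^2)$ with norm $O(1)$ \cite[Theorem 1.2]{HK}.
\end{itemize}
Rescale these with $N\approx L$. On any interval $I$ of length $L^2/c_L$, the free evolution on $\T^n_L$ then maps $P_jL^2$ to $L^\beta(I\times\T^n_L)$ with norm $O(1)$. Duality and the Christ--Kiselev lemma \cite{CK} give the corresponding inhomogeneous estimate, from $L^{\beta'}$ to $L^\infty_tL^2_x\cap L^\beta$.

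A product $P_{j_1}u_1\overline{P_{j_2}u_2}\cdots P_{j_{2p+1}}u_{2p+1}$ has frequencies in $O(1)$ unit cubes. By H\"older's inequality, the Duhamel term is therefore a multilinear map of norm $O(|\kappa|)$ on the space with norm $\sum_j\|P_ju\|_{L^\infty_tL^2_x\cap L^\beta}$.

Fix $R>0$. For small $\kappa$, any two data with $\|\cdot\|_*\le R$ generate solutions on $I$, and their distance in $\|\cdot\|_*$ grows by at most a factor $1+C|\kappa|R^{2p}$. The interval $[0,MT_R]$ is covered by $M/|\kappa|+1$ such intervals. So, near any solution bounded by $R/2$, the flow on $[0,MT_R]$ is Lipschitz, with a constant depending only on $R$ and $M$.

The same argument on $\R^n$ shows that $\cT$ is a bounded multilinear operator on $Z$. Choose a Schwartz function $\tilde g_0$ close to $g(0)$ in $Z$. The solution $\tilde g$ of \eqref{CR} with this datum exists on $[0,M]$ and stays close to $g$ in $Z$. By \eqref{tameT} it is bounded in every $\Sigma^k$.

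Let $\tilde a$ be the profile of the solution of \eqref{NLS} with datum $\tilde g_0$. Theorem~\ref{t1}, with $\ell>n$, gives $\sup_{t\le MT_R}\|\tilde a(t)-\tilde g(t/T_R)\|_Z\to0$. The Lipschitz bound now yields
\[
\limsup\,\sup_{t\le MT_R}\|a(t)-g(t/T_R)\|_Z\le C\|\tilde g_0-g(0)\|_Z,
\]
where $C$ depends only on $M$ and $\sup\|g\|_Z$. Let $\tilde g_0\to g(0)$. \qed

\end{document}
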